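\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Transverse instability of thin Einstein--Vlasov shells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that thin static shells of the Einstein--Vlasov system, of any compactness up to the limit $8/9$, can be linearly and nonlinearly unstable under perturbations which break the spherical symmetry.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

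The Einstein--Vlasov system describes a collisionless gas moving in the spacetime that it curves. It is the basic model for relativistic star clusters. Its Cauchy problem is well understood \cite{CB,Ri}, Minkowski space is stable \cite{FJS,LT}, and many static solutions are known, among them shells of matter around an empty cavity \cite{Re1,An1,AFT}.

Much less is known about the stability of these static solutions. As the review \cite{Re2} emphasizes, the rigorous theory has been developed under spherical symmetry, where the gravitational field has no dynamics of its own. To our knowledge, no non-spherical growing mode has been rigorously obtained for any static solution, and no nonlinear instability theorem is available outside spherical symmetry.

In this paper we obtain both for a family of thin shells. A shell of radius $1$ and small thickness $\eps$ in this family has of the order of $\eps^{-1}$ independent non-spherical growing modes or more, with rates of order $\eps^{-1/2}$. This holds whether the shell is weakly or strongly relativistic. We also construct exact solutions which start arbitrarily close to the shell and reach a fixed distance from all spherically symmetric spacetimes, measured by a scalar curvature invariant.

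The mechanism is the bending instability, predicted for Newtonian stellar sheets by Toomre \cite{To}; see also \cite{KMC,MS}. Particles which follow a corrugation of the sheet exert a centrifugal force that amplifies it. In general relativity, an instability of this kind has been reported for infinitely thin membranes and fluid shells by Yang, Bonga and Pan \cite{YBP} and by Pitre, Schneider and Poisson \cite{PSP}. These works are the closest to ours. They are linear, and they replace the matter by junction conditions. Here the solutions are smooth, and the kinetic structure of the layer has to be resolved.

\subsection{The Einstein--Vlasov system}
The gravitational constant and the speed of light are equal to one. We use coordinates $(t,x)\in\R\times\R^3$ and covariant momenta $p\in\R^3$. The particles have rest mass $m_0\geq0$. The conditions $g^{\alpha\beta}p_\alpha p_\beta=-m_0^2$, $p^0>0$ determine the Hamiltonian $H=H[g]=-p_0$. The unknowns are the metric $g$ and the density $f(t,x,p)\geq0$, and the system is
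\begin{gather}
\pa_tf+\{f,H\}=0,\qquad \{a,b\}=\pa_xa\cdot\pa_pb-\pa_pa\cdot\pa_xb,\label{vlasov}\\
\Ric_{\alpha\beta}=8\pi S_{\alpha\beta},\qquad
S_{\alpha\beta}=|\det g|^{-1/2}\int f\,\Big(p_\alpha p_\beta+\frac{m_0^2}2g_{\alpha\beta}\Big)\frac{dp}{p^0}.\label{einstein}
\end{gather}
All positive values of $m_0$ are equivalent by a scaling of $p$.

To state a result which does not depend on coordinates, we use the discriminant
$$\mathcal D[g]=\prod_{i<j}(\mu_i-\mu_j)^2,$$
where the $\mu_i$ are the four eigenvalues of $\Ric^\alpha{}_\beta$. It is a scalar polynomial in the curvature. It vanishes identically for every spherically symmetric metric, static or not, since the directions tangent to the spheres give a double eigenvalue.

\subsection{The static shells}
Fix $v\in(0,1]$, which will be the speed of the particles, and put $m_0=\sqrt{1-v^2}$. Fix $G\in C^\infty(\R)$ with $G=0$ on $[0,\infty)$ and $G'<0$ on $(-\infty,0)$. Fix also $0\leq\beta\in C_c^\infty(-1,1)$ with $\int\beta=1$. All constants may depend on $v$, $G$ and $\beta$.

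The profile of the shell is the solution of
\begin{equation}\label{profile}
\begin{gathered}
U''=c_0\,n(U),\qquad U(0)=0,\quad U'(0)=-v^2,\\
n(U)=\int_\R G\Big(\frac{q^2}2+U\Big)dq,\qquad c_0=4\pi(1+2v^2).
\end{gathered}
\end{equation}
The quantity $\frac12U'^2+c_0\int_U^0n$ is constant. Hence $U$ is negative and strictly convex on an interval $(0,y_*)$, is affine outside, and satisfies $U'(y_*)=v^2$. We set $I=[0,y_*+1]$.

We write $z=|x|-1$, $L=|x\times p|$ and $E_L=\sqrt{m_0^2+L^2}$. We call $\mathcal L=\{z\in\eps I\}$ the layer.

\begin{prop}\label{shells}
For small $\eps>0$, the system \eqref{vlasov}, \eqref{einstein} has a smooth static solution
$$g^0=-N(z)^2dt^2+dz^2+r(z)^2d\omega^2,\qquad f^0=F(e_\eps,L)\,\mathbf 1_{\mathcal L},$$
where
\begin{equation}\label{ansatz}
e_\eps=\frac1\eps\Big(\frac{H[g^0]}{E_L}-1\Big),\qquad
F(e,L)=\frac{\eps^{-7/4}}{2\pi v}\,G(e)\,\beta\Big(\frac{L-v}{\eps^{1/4}}\Big).
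\end{equation}
For $z\leq0$ it is flat, with $N=1$ and $r=1+z$. Beyond the layer it is a Schwarzschild metric of mass $M_\eps$. As $\eps\to0$, $r\to1$ on the layer and
$$2M_\eps\to1-(1+2v^2)^{-2}.$$
\end{prop}

The limiting compactness $2M/r$ takes every value in $(0,8/9)$ for massive particles, and equals $8/9$ for massless ones. The value $8/9$ is the optimal bound of Andr\'easson \cite{An2}. Proposition \ref{shells} is a variant of the constructions in \cite{Re1,An1}, adapted to give a precise description of the layer.

\subsection{Spherically symmetric perturbations}
The linear theory in spherical symmetry goes back to Ipser and Thorne \cite{IT}. Had\v zi\'c and Rein \cite{HR} proved the linear stability of isotropic solutions with small central redshift. Had\v zi\'c, Lin and Rein \cite{HLR} found a growing mode when the central redshift is large. G\"unther, Rein and Straub \cite{GRS} gave a Birman--Schwinger criterion and applied it to shells around a black hole. See \cite{Re2} for further references and \cite{BE} for recent work on the radial problem. The instability of \cite{HLR} needs a strong gravitational field, whereas the one below does not.

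\subsection{Main results: transverse linear and nonlinear instability}

\begin{theorem}[Linear instability]\label{linear}
For every $\alpha\in(0,1/4)$ there is $\kappa_0>0$ with the following property. Let $0<\kappa_1<\kappa_0$. If $\eps$ is small enough, then for every integer $\ell$ such that $\kappa_1\leq\ell\sqrt\eps\leq\kappa_0$, the system \eqref{vlasov}, \eqref{einstein} linearized about $(g^0,f^0)$ has a real solution $e^{\lambda t}(h,\phi)$ of spherical harmonic degree $\ell$, with $h\in H^\infty(\R^3)$, $\phi\in C_c^\infty(\R^6)$ and
\begin{equation}\label{rate}
(1-\alpha)\frac{v\ell}{\sqrt2}\leq\lambda\leq(1+\alpha)\frac{v\ell}{\sqrt2}.
\end{equation}
The linearization of $\Ric^\alpha{}_\beta$, restricted to the tangent planes of the spheres, has a nonzero traceless part. In particular, this solution is not generated by a change of coordinates.
\end{theorem}

\begin{theorem}[Nonlinear instability]\label{main}
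Let $\eps$ be small enough and let $s\geq6$ be an integer. There are $d>0$ and $\lambda>0$ such that, for every small $\delta>0$, the system \eqref{vlasov}, \eqref{einstein} has a classical solution $(g,f)$ on $[0,T^\delta]\times\R^3$, with $f\geq0$ and $T^\delta=\lambda^{-1}|\log\delta|+O(1)$, which satisfies
$$\|g(0)-g^0\|_{H^{s+1}}+\|\pa_tg(0)\|_{H^s}+\|f(0)-f^0\|_{H^s}\leq\delta,
\qquad \sup_x\mathcal D[g](T^\delta,x)\geq d.$$
\end{theorem}

We add some remarks on these statements.

Each degree $\ell$ gives $2\ell+1$ modes by rotation, so there are at least $c/\eps$ of them. The rate \eqref{rate} is the one predicted by the formal membrane equation $\rho\,\pa_t^2\chi+p_T\Delta\chi=0$ for the normal displacement $\chi$, with $p_T=v^2\rho/2$.

Theorem \ref{main} is unconditional. The initial data solve the constraint equations, and the existence of the solution up to time $T^\delta$ is part of the conclusion. All these solutions are time translates of a single one, which converges exponentially to the shell as $t\to-\infty$.

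The results concern the family \eqref{ansatz}, in which the angular momenta lie in an interval of length $O(\eps^{1/4})$. We do not decide whether these shells also have radial growing modes, and we do not describe the evolution after time $T^\delta$.

\subsection{Plan of the proof}
\begin{itemize}
\item The shells are constructed in Section \ref{sec:static}.
\item In Section \ref{sec:lin} we linearize in a wave gauge. We show that violations of the gauge condition grow at a rate $O(\eps^{-1/3})$ at most. This is slower than the modes we are looking for, so those modes solve the full Einstein equations.
\item In Section \ref{sec:limit} we study a limit operator $K$, which describes a plane layer made of streams moving in all tangential directions. In the absence of transverse modulation, translation of the layer gives the eigenvalue $1$. We prove that it is simple, by a form of Antonov's inequality (compare \cite{KS,HRS}), and compute how it moves with the transverse wave number.
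\item In Section \ref{sec:mode} we write the linearized system as a fixed point problem and show that it is close to $K$ in operator norm. This gives Theorem \ref{linear}.
\item In Sections \ref{sec:app} and \ref{sec:nonlin} we prove Theorem \ref{main}. We combine an approximate solution of high order with an energy estimate for the remainder. This is the scheme of Grenier \cite{Gr}, applied to a quasilinear system as in \cite{RT}. As in \cite{DM}, we start the construction from infinite time. The constraint equations then follow from the gauge estimate and need not be solved separately.
\end{itemize}

\section{Construction of the shells}\label{sec:static}

We first fix coordinates on phase space. Let $\mathcal B\simeq SO(3)$ be the unit tangent bundle of $S^2$. It carries the measure $d\varpi=d\omega\,d\theta/2\pi$, where $\theta$ is the angle in the fibre. A point of phase space with $L>0$ is described by $(z,p_z,L,\varpi)$, where $\varpi\in\mathcal B$ gives the angular position and the direction of the tangential momentum. We have
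$$dx\,dp=2\pi L\,dz\,dp_z\,dL\,d\varpi.$$
To $\varpi$ we attach the orthonormal frame made of $N^{-1}\pa_t$, the direction $\varpi$, its rotation by $\pi/2$, and $\pa_z$. In this frame the metric is the Minkowski matrix $\eta$, and the momentum is
$$P=(P^0,L/r,0,p_z),\qquad P^0=\big(m_0^2+L^2/r^2+p_z^2\big)^{1/2},\qquad H[g^0]=NP^0.$$
In the layer we use the variables $z=\eps y$ and $p_z=\sqrt\eps\,q$.

\begin{proof}[Proof of Proposition \ref{shells}]
The function $F(e_\eps,L)$ solves the static Vlasov equation. Its stress-energy tensor is diagonal, with energy density $\rho$, radial pressure $p_r$ and tangential pressure $p_T$. Two of the Einstein equations are
\begin{equation}\label{ode}
-\frac{2r''}r+\frac{1-r'^2}{r^2}=8\pi\rho,\qquad
\frac{N''}N+\frac{r''}r+\frac{N'r'}{Nr}=8\pi p_T.
\end{equation}
Put $N=1+\eps W(y)$ and $r=1+\eps R(y)$. Then $e_\eps$ is a smooth function of $(\eps,L,W,R,q)$, and it equals $q^2/2+W-v^2R$ at $\eps=0$, $L=v$. Therefore $\eps\rho$ and $\eps p_T$ are smooth functions of $(W,R)$. They converge in $C^\infty_{loc}$ to $n(W-v^2R)$ and $\frac{v^2}2n(W-v^2R)$ respectively. The equations \eqref{ode} become
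$$R''=-4\pi r\,\eps\rho+\eps\frac{1-R'^2}{2r},\qquad
W''=N\Big(8\pi\eps p_T-\frac{R''}r\Big)-\eps\frac{W'R'}r.$$
For $y\leq0$ we take $W=0$ and $R=y$. There $e_\eps\geq0$, so this is a vacuum solution, and we continue it to $y>0$.

The limit system is $R''=-4\pi n$, $W''=4\pi(1+v^2)n$, and in this limit $W-v^2R$ solves \eqref{profile}. By continuous dependence, the solution exists on $I$ for small $\eps$ and converges in $C^\infty(I)$ to the limit solution. In particular $e_\eps>0$ near $y=y_*+1$ for all $L$ in the support of $F$. We continue by the vacuum solution beyond this point, and $f^0$ is smooth.

The difference between the Einstein tensor and $8\pi T$ is now of the form $\mathcal C(z)\,dz^2$. It is divergence free, so $Nr^2\mathcal C$ is constant. It vanishes in the cavity, hence everywhere.

Finally, $c_0\int n(U)\,dy=2v^2$. At the outer edge of the layer, $r'$ thus tends to $1-8\pi v^2/c_0=(1+2v^2)^{-1}>0$. Since $r'^2=1-2M_\eps/r$ there, the proposition follows.
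\end{proof}

We record what will be used later. Uniformly in $\eps$, the functions $N$, $1/N$ and $N'$ are bounded, and so is $r'/r$ for $z\geq-1/2$. The curvature is $O(1+\eps^{-1}\mathbf 1_{\mathcal L})$. The curvature and $N'$ decay at infinity together with their derivatives. Moreover,
\begin{equation}\label{econv}
e_\eps\longrightarrow e=\frac{q^2}2+U(y)\quad\text{in } C^\infty_{loc}\big([-1,y_*+1]\times\R\big),
\end{equation}
uniformly for $|L-v|\leq2\eps^{1/4}$. It follows that
$$\mathcal O=\{-1\leq y\leq y_*+1,\ e_\eps\leq v^2/2,\ |L-v|\leq2\eps^{1/4}\}$$
is a compact invariant neighbourhood of $\supp f^0$, which does not meet $y=-1$ or $y=y_*+1$. At fixed $L$, the function $e_\eps$ has a single critical point in $\mathcal O$, which is a nondegenerate minimum.

Let $Z_t$ be the flow of $D=\{\cdot,H[g^0]\}$. If $X$ generates the unit speed geodesic flow on $\mathcal B$, then $X=\{\cdot,L\}$ and
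\begin{equation}\label{Dsplit}
D=D_{rad}+\Omega X,\qquad D_{rad}=\pa_{p_z}H\,\pa_z-\pa_zH\,\pa_{p_z},\qquad \Omega=\pa_LH=\frac{N^2L}{r^2H}.
\end{equation}

\begin{lem}\label{flow}
For fixed $\eps$, all derivatives of $Z_t$ grow at most polynomially in $t$ on $\mathcal O$.
\end{lem}
\begin{proof}
The radial motion is periodic. Since the minimum is nondegenerate, its period $\mathsf T$ is a smooth positive first integral on $\mathcal O$. After one period, a particle has been rotated around its angular momentum by an angle $\Theta$, which is also a smooth first integral. Thus, for every integer $j$, $Z_t$ is the composition of $Z_{t-j\mathsf T}$ with the rotation of angle $j\Theta$. At a given point, choose $j=O(|t|)$ such that $t-j\mathsf T$ is bounded, and differentiate.
\end{proof}

\section{The linearized equations about the shell}\label{sec:lin}

\subsection{The gauge condition}
Let $C_\alpha=g_{\alpha\beta}g^{\mu\nu}(\Gamma^\beta_{\mu\nu}[g]-\Gamma^\beta_{\mu\nu}[g^0])$. The reduced system consists of \eqref{vlasov} and
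\begin{equation}\label{reduced}
\Ric_{\alpha\beta}-\nabla_{(\alpha}C_{\beta)}=8\pi S_{\alpha\beta}.
\end{equation}
This is a quasilinear wave equation for $g$. For a solution of the reduced system, the Bianchi identity and the conservation of the stress-energy tensor give
\begin{equation}\label{gaugeeq}
\Box_gC_\alpha+\Ric_\alpha{}^\beta C_\beta=0.
\end{equation}

We measure tensors with the Riemannian metric $N^2dt^2+dz^2+r^2d\omega^2$, and integrate over $\{t=0\}$ with its induced volume. From now on $\nabla$ denotes the covariant derivative of $g^0$ in the spatial directions. Since the slices are totally geodesic, $\nabla$ preserves this Riemannian metric. The covariant derivative along $N^{-1}\pa_t$ differs from $N^{-1}\pa_t$ by a matrix of size $O(|N'|)$. Hence, on tensors,
\begin{equation}\label{box}
-\Box_{g^0}=N^{-2}\pa_t^2+\nabla^*\nabla+(\text{terms of order at most one}).
\end{equation}
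The coefficients of the last terms are bounded uniformly in $\eps$ and decay at infinity. We shall also use the trace inequality
\begin{equation}\label{trace}
\frac1\eps\int_{\mathcal L}|h|^2\lesssim\sup_{z\in\eps I}\int_{S^2}|h|^2d\omega\lesssim\|h\|_{L^2}\|\nabla h\|_{L^2}+\|h\|_{L^2}^2.
\end{equation}

\begin{lem}\label{gauge}
Let $c>0$, let $\eps$ be small enough, and let $\lambda\geq c\,\eps^{-1/2}$. Let $g$ be a metric on $\{t\leq t_0\}$ such that $g-g^0$ and its derivatives of order at most two are $O(e^{\lambda t})$, uniformly in $x$. Assume that the slices are uniformly spacelike and $\pa_t$ is uniformly timelike. If $C$ solves \eqref{gaugeeq} and $\|C\|_{H^2}+\|\pa_tC\|_{H^1}=O(e^{\lambda t})$, then $C=0$.
\end{lem}
\begin{proof}
Suppose first that $g=g^0$, and set
$$\mathsf E=\int N^{-2}|\pa_tC|^2+|\nabla C|^2+\eps^{-2/3}|C|^2.$$
By \eqref{trace}, $\eps^{-1}\|C\|^2_{L^2(\mathcal L)}\lesssim\eps^{1/3}\mathsf E$. The contribution of the Ricci tensor to $\mathsf E'$ is therefore bounded by a multiple of
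$$\eps^{-1}\|C\|_{L^2(\mathcal L)}\|\pa_tC\|_{L^2}\lesssim\eps^{-1/3}\mathsf E.$$
The last term of $\mathsf E$ contributes $O(\eps^{-1/3})\mathsf E$, and the lower order terms in \eqref{box} contribute $O(1)\mathsf E$. Thus $\mathsf E'\leq C_1\eps^{-1/3}\mathsf E$, with $C_1$ independent of $\eps$.

For a general $g$, replace the first two terms of $\mathsf E$ by the usual energy of $\Box_g$. This adds $O_\eps(e^{\lambda t})\mathsf E$ to the right-hand side, and $e^{\lambda t}$ is integrable at $-\infty$. We obtain
$$\mathsf E(t)\lesssim e^{C_1\eps^{-1/3}(t-t')}\mathsf E(t')\qquad (t'\leq t).$$
Since $\mathsf E(t')=O(e^{2\lambda t'})$ and $2\lambda>C_1\eps^{-1/3}$, it remains to let $t'\to-\infty$.
\end{proof}

\subsection{The equation for the modes}
We look for solutions $e^{\lambda t}(h,\phi)$ of the linearized reduced system, with $\re\lambda>0$. The variation of the Hamiltonian is
$$H_h=-\frac{N}{2P^0}\,h(P,P).$$
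The linearized Vlasov equation is $(\lambda+D)\phi=\{H_h,f^0\}$, that is,
\begin{equation}\label{phi}
\phi=R_\lambda\{H_h,f^0\},\qquad R_\lambda a=\int_0^\infty e^{-\lambda t}\,a\circ Z_{-t}\,dt.
\end{equation}
Let $S[\phi]$ be the tensor in \eqref{einstein} computed with $g^0$ and $\phi$. For any symmetric tensor $k$,
\begin{equation}\label{bk}
\int S[\phi]\cdot\bar k=\iint\phi\,\overline{b_k}\,dx\,dp,\qquad
b_k=\frac1{P^0}\sum_{\alpha,\beta}\Big(P_\alpha P_\beta+\frac{m_0^2}2\eta_{\alpha\beta}\Big)k_{\alpha\beta},
\end{equation}
where the components are taken in the orthonormal frame. The linearization of \eqref{reduced} is
\begin{equation}\label{mode}
\mathcal M(\lambda)h:=-\Box_\lambda h+\mathcal Rh-16\pi S\big[R_\lambda\{H_h,f^0\}\big]=0.
\end{equation}
Here $\Box_\lambda$ is $\Box_{g^0}$ with $\pa_t$ replaced by $\lambda$. The matrix $\mathcal R$ contains the curvature terms of the Lichnerowicz operator and the variation of $S$ with respect to $g$ at fixed $f$. It is $O(1+\eps^{-1}\mathbf 1_{\mathcal L})$ and decays at infinity. The principal part of \eqref{mode} is given by the form
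$$Q_\lambda(h,k)=\int\nabla h\cdot\nabla\bar k+\lambda^2N^{-2}h\cdot\bar k.$$

\begin{lem}\label{fredholm}
Fix $\eps$. For every integer $s\geq0$, the operator $\mathcal M(\lambda):H^{s+1}\to H^{s-1}$ has an inverse which is meromorphic in $\re\lambda>0$. Every $H^1$ solution of \eqref{mode} belongs to $H^\infty$, and the function $\phi$ in \eqref{phi} is then smooth and supported in $\supp f^0$.
\end{lem}
\begin{proof}
Since $\re(\bar\lambda Q_\lambda(h,h))=\re\lambda\,\big(\|\nabla h\|_{L^2}^2+|\lambda|^2\|h/N\|_{L^2}^2\big)$, the principal part is an isomorphism from $H^{s+1}$ to $H^{s-1}$. By Lemma \ref{flow}, $R_\lambda$ is bounded and holomorphic on the $H^s$ functions supported in $\supp f^0$. The remaining terms of $\mathcal M(\lambda)$ therefore map $H^{s+1}$ to $H^s$, with coefficients that decay at infinity. They are compact from $H^{s+1}$ to $H^{s-1}$. For large real $\lambda$ they are dominated by $Q_\lambda$, so $\mathcal M(\lambda)$ is injective. The analytic Fredholm theorem gives the first claim, and the gain of one derivative gives the second.
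\end{proof}

\section{Study of the limit operator}\label{sec:limit}

Let $D_0=q\pa_y-U'\pa_q$, and let $\mathcal H$ be the space $L^2(\{e<0\},|G'(e)|\,dy\,dq)$, with scalar product $(\cdot,\cdot)$. The operator $D_0$ is skew-adjoint on $\mathcal H$. Its kernel consists of the functions of $e$, and we denote by $\Pi$ the orthogonal projection on it. The orbits of $D_0$ in $\{e\leq0\}$ have bounded periods, so $D_0$ has a bounded inverse on the range of $1-\Pi$. We shall use the identities
\begin{equation}\label{ident}
D_0q=-U',\qquad D_0^2q=-U''q,\qquad\int|G'(e)|\,q^2dq=n(U)=U''/c_0.
\end{equation}

For $\psi,\tilde\psi\in L^2(I)$, with primitives $w=\int_0^y\psi$ and $\tilde w=\int_0^y\tilde\psi$, define
\begin{equation}\label{B}
\langle B(\zeta)\psi,\tilde\psi\rangle=\big((\zeta+D_0)^{-1}D_0w,\tilde w\big),\qquad\re\zeta>0.
\end{equation}
This is a compact operator on $L^2(I)$. For small $\zeta$ we can expand
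$$(\zeta+D_0)^{-1}D_0=\sum_{j\geq0}(-\zeta)^jD_0^{-j}(1-\Pi).$$
The odd powers change the parity in $q$ and do not contribute to \eqref{B}. Hence
\begin{equation}\label{Bexp}
\begin{gathered}
B(\zeta)=B_0+\zeta^2B_1+O(|\zeta|^4),\\
\langle B_0\psi,\psi\rangle=\|(1-\Pi)w\|^2,\qquad
\langle B_1\psi,\psi\rangle=-\|D_0^{-1}(1-\Pi)w\|^2.
\end{gathered}
\end{equation}

\begin{lem}\label{antonov}
We have $0\leq c_0B_0\leq1$. The kernel of $1-c_0B_0$ is spanned by $\psi_0=U''$, and $\langle B_1\psi_0,\psi_0\rangle=-\int n(U)\,dy<0$.
\end{lem}
\begin{proof}
Let $\psi$ be real and set $u=D_0^{-1}(1-\Pi)w$, which is odd in $q$. Then
$$J:=\langle B_0\psi,\psi\rangle=\|D_0u\|^2=(w,D_0u)=-(q\psi,u).$$
On each half orbit $\{q>0\}$, both $u$ and $q$ vanish at the end points, and $q$ is a positive solution of $D_0^2q+U''q=0$. It is thus the Dirichlet ground state of $-D_0^2-U''$, with eigenvalue $0$. Consequently $(U''u,u)\leq J$, with equality only if $u/q$ is a function of $e$. By the Cauchy--Schwarz inequality and \eqref{ident},
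$$J^2\leq(U''u,u)\int_0^{y_*}\frac{n(U)\psi^2}{U''}\,dy\leq\frac J{c_0}\|\psi\|^2_{L^2(I)}.$$
This proves $c_0B_0\leq1$.

If equality holds and $\psi\neq0$, then $\psi$ is supported in $[0,y_*]$, and $u/q$ is both a function of $e$ and a multiple of $\psi/U''$. So $\psi/U''$ is constant. Conversely, for $\psi=U''$ we have $(1-\Pi)w=U'$ and $u=-q$. Then $J=(U''q,q)=\|\psi\|^2/c_0$ and $\|u\|^2=\int n(U)\,dy$.
\end{proof}

We now couple the streams. Let $\Sym$ be the space of complex symmetric $4\times4$ matrices, with its Hermitian product. Rotation of angle $\theta$ in the tangential plane splits it into an orthogonal sum $\bigoplus_{|j|\leq2}\Sym_j$, where the rotation acts on $\Sym_j$ as $e^{ij\theta}$. The space $\Sym_2\oplus\Sym_{-2}$ consists of the traceless tangential matrices. Put
$$\xi_\theta=(1,v\cos\theta,v\sin\theta,0),\qquad
(S_\theta)_{\alpha\beta}=(\xi_\theta)_\alpha(\xi_\theta)_\beta+\frac{m_0^2}2\eta_{\alpha\beta}.$$
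We equip $\T=\R/2\pi\mathbb Z$ with the measure $d\theta/2\pi$. Between $L^2(I;\Sym)$ and $L^2(I\times\T)$ we define
$$\mathcal Ea=-\frac12a(\xi_\theta,\xi_\theta),\qquad \mathcal Sb=-16\pi\int_\T b\,S_\theta\,\frac{d\theta}{2\pi}.$$
For $\kappa,\sigma>0$, the limit operator on $L^2(I;\Sym)$ is
\begin{equation}\label{K}
K(\kappa,\sigma)=\mathcal S\,B(\zeta)\,\mathcal E,\qquad\zeta=\zeta(\theta)=\sigma+i\kappa v\cos\theta.
\end{equation}

\begin{prop}\label{limit}
There is a closed disc $\Delta$ centred at $1$ and not containing $0$ such that, for small $\kappa$ and $0<\sigma\leq\kappa$, the following holds. The operator $K(\kappa,\sigma)$ has exactly one spectral value $\mu$ in $\Delta$. It is an algebraically simple eigenvalue, and
\begin{equation}\label{mu}
\mu=1-c_*\Big(\sigma^2-\frac{\kappa^2v^2}2\Big)+O(\kappa^4),\qquad c_*>0.
\end{equation}
The eigenvector has a nonzero component in $\Sym_2$.
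\end{prop}
\begin{proof}
The nonzero eigenvalues of $K$ are those of $\mathcal E\mathcal SB(\zeta)$, with the same algebraic multiplicities. The operator $\mathcal E\mathcal S$ is the convolution in $\theta$ with
$$4\pi\big(2(1-v^2\cos\theta)^2-m_0^4\big)=c_0-16\pi v^2\cos\theta+4\pi v^4\cos2\theta.$$
Its Fourier coefficients are $c_0$, $c_{\pm1}=-8\pi v^2$ and $c_{\pm2}=2\pi v^4$, and the others vanish. In particular $c_j<c_0$ for $j\neq0$. By Lemma \ref{antonov}, $1$ is a simple eigenvalue of the compact self-adjoint operator $\mathcal E\mathcal SB_0$, with eigenvector $\psi_0$.

We apply perturbation theory with \eqref{Bexp}. The mean of $\zeta^2$ over $\T$ is $\sigma^2-\kappa^2v^2/2$. This gives \eqref{mu}, with $c_*=-c_0\langle B_1\psi_0,\psi_0\rangle/\|\psi_0\|^2$, and an eigenvector $\psi=\psi_0+O(\kappa^2)$.

The coefficient of $e^{2i\theta}$ in $\zeta^2$ is $-\kappa^2v^2/4$. The corresponding coefficient $\psi_2$ of $\psi$ therefore satisfies
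$$(\mu-c_2B_0)\psi_2=-\frac{c_2\kappa^2v^2}4B_1\psi_0+O(\kappa^4).$$
Since $B_1\psi_0\neq0$, we have $\psi_2\neq0$. The eigenvector of $K$ is $a=\mathcal SB(\zeta)\psi$, and $\mathcal Ea=\mu\psi$. Its component in $\Sym_2$ is thus nonzero.
\end{proof}

\section{Study of the operator $\mathcal M(\lambda)$. Transverse linear instability}\label{sec:mode}

In this section $\lambda$ is real, and
$$\kappa=\ell\sqrt\eps,\qquad\sigma=\lambda\sqrt\eps$$
stay in a fixed compact subset of $(0,\infty)$. All estimates, including the terms $o(1)$ as $\eps\to0$, are uniform on this set.

\subsection{Separation of the angular variables}
Consider the functions on $\mathcal B\simeq SO(3)$ which have degree $\ell$ and are invariant under the rotations of $\R^3$ around a fixed axis. By the Peter--Weyl theorem, they form a space of dimension $2\ell+1$, on which $\pa_\theta$ and $X$ act as two of the generators of the representation of spin $\ell$. It has an orthonormal basis $(\mathbf e_j)_{|j|\leq\ell}$ such that
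$$\pa_\theta\mathbf e_j=ij\,\mathbf e_j,\qquad
X\mathbf e_j=\frac i2(\alpha_j\mathbf e_{j+1}+\alpha_{j-1}\mathbf e_{j-1}),\qquad
\alpha_j=\sqrt{(\ell-j)(\ell+j+1)}.$$
We identify $\mathbf e_j$ with $e^{ij\theta}\in L^2(\T)$, and extend $X$ by zero to the other Fourier modes. Then $X$ is skew-adjoint, and
\begin{equation}\label{X}
\|X\|\leq\ell,\qquad X/\ell\to i\cos\theta\quad\text{strongly as }\ell\to\infty.
\end{equation}

Let $\mathcal X$ be the space of symmetric $H^1$ tensors which have degree $\ell$ and the same invariance. We give it the norm
$$\|h\|^2=\int|\nabla h|^2+\eps^{-1}|h|^2.$$
In the frame attached to $\varpi$, the components of $h\in\mathcal X$ are $\sum_{|j|\leq2}\mathbf e_jA_j(z)$ with $A_j\in\Sym_j$. We represent $h$ by $A=\sum A_j$. Then $\int|h|^2d\omega=|A|^2$, the derivative $\nabla_zh$ is represented by $A'$, and the angular derivatives are $O(\ell|A|)$ in $L^2(S^2)$ near the layer. The function $h(\xi_0,\xi_0)$ on $\mathcal B$ is identified with $A(\xi_\theta,\xi_\theta)$, and similarly for other contractions.

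Define $\mathcal T:\mathcal X\to L^2(I;\Sym)$ by $\mathcal Th(y)=\sqrt\eps\,A'(\eps y)$. It is bounded uniformly in $\eps$. By \eqref{trace}, for $y\in I$,
\begin{equation}\label{Aest}
|A(\eps y)|\lesssim\eps^{1/4}\|h\|,\qquad A(\eps y)-A(0)=\sqrt\eps\int_0^y\mathcal Th.
\end{equation}

Conversely, fix $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. For $a\in L^2(I;\Sym)$, extended by zero, let $\mathcal Ia\in\mathcal X$ be represented by
$$A(z)=\sqrt\eps\,\chi(z/\sqrt\eps)\int_0^{z/\eps}a(y)\,dy.$$
Then $\mathcal T\mathcal I=\mathrm{Id}$. This function $A$ is $O(\sqrt\eps\|a\|)$ and is supported in an interval of length $O(\sqrt\eps)$. Hence the $L^2$ norms of $\eps^{-1/2}A$, of $\ell A$, and of $A'$ outside the layer are all $O(\eps^{1/4}\|a\|)$. It follows that $\mathcal I$ is uniformly bounded and
\begin{equation}\label{QI}
Q_\lambda(\mathcal Ia,k)=\langle a,\mathcal Tk\rangle+O(\eps^{1/4})\|a\|\|k\|.
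\end{equation}

\subsection{The response of the matter}
The following estimate is the main step.

\begin{prop}\label{response}
For $h,k\in\mathcal X$ and $\phi$ given by \eqref{phi},
$$16\pi\int S[\phi]\cdot\bar k=\langle K(\kappa,\sigma)\mathcal Th,\mathcal Tk\rangle+o(1)\|h\|\|k\|.$$
\end{prop}

The left-hand side is $\eps^{-1}$ times a bilinear expression in the values of $h$ and $k$ on the layer. These values may be of size $\eps^{1/4}$, which is too large. We have to show that only their variation across the layer, of size $\eps^{1/2}$, contributes.

\begin{proof}
By density we may take $h,k$ smooth, with $\|h\|=\|k\|=1$. For a function $a$ on phase space, let $|a|_\infty$ be the supremum of $\|a\|_{L^2(\mathcal B)}$ over the points $(z,p_z,L)$ of $\supp f^0$. By \eqref{Dsplit}, $Z_t$ acts as the radial flow composed with a unitary operator on $L^2(\mathcal B)$. Hence
\begin{equation}\label{Rbound}
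|R_\lambda a|_\infty\leq\lambda^{-1}|a|_\infty,\qquad|Xa|_\infty\leq\ell|a|_\infty\lesssim\lambda|a|_\infty.
\end{equation}
Writing $F_e$ and $F_L$ for the derivatives of $F$ evaluated at $(e_\eps,L)$, we have
\begin{equation}\label{Fbound}
\int|F_e|\,dz\,dp_z\,dL\lesssim1,\qquad\int|F_L|\,dz\,dp_z\,dL\lesssim\eps^{-1/4}.
\end{equation}

\emph{Step 1: decomposition of $H_h$ and $b_k$.}
Write $H_h=H^{(0)}+H^{(1)}$ and $b_k=b^{(0)}+b^{(1)}$, where $H^{(0)}$ and $b^{(0)}$ are the values at $z=p_z=0$. They depend only on $L$ and $\varpi$. On $\supp f^0$, the vector $P$ differs by $O(\sqrt\eps)$ from its value at $z=p_z=0$, and that value is $\xi_0+O(\eps^{1/4})$. Also $N=1+O(\eps)$. Thus \eqref{Aest} gives
\begin{equation}\label{split}
|H_h|_\infty+|b_k|_\infty+|b^{(0)}|_\infty\lesssim\eps^{1/4},\qquad
|\eps^{-1/2}H^{(1)}-w|_\infty+|\eps^{-1/2}b^{(1)}-\tilde w|_\infty\lesssim\eps^{1/4},
\end{equation}
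where
$$w(y,\theta)=\int_0^y\mathcal E\mathcal Th,\qquad\tilde w(y,\theta)=\int_0^yS_\theta\cdot\mathcal Tk.$$
These functions, extended by constants outside $I$, are trigonometric polynomials of degree two in $\theta$. They are bounded in $C^{1/2}$ with respect to $y$.

\emph{Step 2: decomposition of $\phi$.}
Put $\Omega_L=L/E_L$. On $\supp f^0$ we have $H=E_L+O(\eps)$ and $\Omega=\Omega_L+O(\eps)$. Therefore
$$\pa_Le_\eps=\frac1{\eps E_L}\Big(\Omega-\frac{HL}{E_L^2}\Big)=O(1).$$
Since $D_{rad}H^{(0)}=0$,
$$\{H_h,f^0\}=\frac{F_e}{\eps E_L}D_{rad}H^{(1)}+\big(F_e\,\pa_Le_\eps+F_L\big)XH_h.$$
The functions $F_e$, $F_L$ and $E_L$ commute with $R_\lambda$. By \eqref{Rbound}, \eqref{Fbound} and \eqref{split}, the second term contributes $O(\eps^{-1/4}\eps^{1/4}\eps^{1/4})=O(\eps^{1/4})$ to \eqref{bk}. The first term contributes to $\phi$ the quantity $(\eps E_L)^{-1}F_e\,u$, where
$$u=R_\lambda D_{rad}H^{(1)}=\mathcal A_\eps H^{(1)},\qquad\mathcal A_\eps=1-R_\lambda(\lambda+\Omega X).$$
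The operator $\mathcal A_\eps$ is uniformly bounded for $|\cdot|_\infty$, so $|u|_\infty\lesssim\sqrt\eps$.

\emph{Step 3: the contribution of $b^{(0)}$.}
We have $(\lambda+D_{rad}+\Omega X)u=D_{rad}H^{(1)}$. Multiply by $F_e$ and integrate in $(z,p_z)$ at fixed $L$. The terms containing $D_{rad}$ disappear, and we find
$$(\lambda+\Omega_LX)\int F_e\,u\,dz\,dp_z=-\int F_e\,(\Omega-\Omega_L)Xu\,dz\,dp_z.$$
Since $X$ is skew-adjoint and $\Omega-\Omega_L=O(\eps)$, this implies
$$\Big\|\int F_e\,u\,dz\,dp_z\Big\|_{L^2(\mathcal B)}\lesssim\eps^{3/2}\int|F_e|\,dz\,dp_z.$$
As $b^{(0)}$ does not depend on $(z,p_z)$, its contribution to \eqref{bk} is $O(\eps^{-1}\eps^{3/2}\eps^{1/4})=O(\eps^{3/4})$.

\emph{Step 4: passage to the limit.}
By the previous steps and \eqref{split},
\begin{equation}\label{mainterm}
\int S[\phi]\cdot\bar k=\int\frac{L}{vE_L}\,G'(e_\eps)\,\langle\mathcal A_\eps w,\tilde w\rangle_{L^2(\T)}\;\eps^{-1/4}\beta\Big(\frac{L-v}{\eps^{1/4}}\Big)dy\,dq\,dL+O(\eps^{1/4}).
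\end{equation}
In the time $\tau=t/\sqrt\eps$, the radial flow is the Hamiltonian flow of $E_Le_\eps$ in $(y,q)$. By \eqref{econv}, it converges to the flow of $D_0$ on bounded intervals of $\tau$. Let $y_\tau$ and $\Omega_\tau$ be the values of $y$ and $\Omega$ along the backward orbit. Then
$$\mathcal A_\eps w=w-\int_0^\infty e^{-\sigma\tau}\exp\Big(-\kappa\frac X\ell\int_0^\tau\Omega_{\tau'}d\tau'\Big)\Big(\sigma+\kappa\,\Omega_\tau\frac X\ell\Big)w(y_\tau)\,d\tau.$$
We have $\Omega_\tau\to v$ uniformly. By \eqref{X}, the exponential converges strongly to $e^{-i\kappa v\tau\cos\theta}$. The function $w$ ranges in a compact subset of $C(I;L^2(\T))$, and the integrand is $O(e^{-\sigma\tau})$. Hence, uniformly in $h$,
$$\mathcal A_\eps w=w-\zeta(\zeta+D_0)^{-1}w+o(1)=(\zeta+D_0)^{-1}D_0w+o(1).$$
Since $G'=-|G'|$, the right-hand side of \eqref{mainterm} equals
$$-\int_\T\big\langle B(\zeta)\mathcal E\mathcal Th,\,S_\theta\cdot\mathcal Tk\big\rangle\frac{d\theta}{2\pi}+o(1).$$
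After multiplication by $16\pi$, this is the stated formula.
\end{proof}

\subsection{Existence of a growing mode}
\begin{proof}[Proof of Theorem \ref{linear}]
Let $\sigma_\pm=(1\pm\alpha)\kappa v/\sqrt2$, so that $\sigma_+\leq\kappa$. Choose $\kappa_0$ so small that, for $\kappa\leq\kappa_0$, Proposition \ref{limit} applies, $\mu$ lies in the interior of $\Delta$, and
\begin{equation}\label{sign}
\re\mu(\kappa,\sigma_-)>1>\re\mu(\kappa,\sigma_+).
\end{equation}
We work on the compact set $\kappa_1\leq\kappa\leq\kappa_0$, $\sigma_-\leq\sigma\leq\sigma_+$. On this set $Q_\lambda$ is uniformly coercive on $\mathcal X$.

Define $\mathcal N=\mathcal N_\eps(\sigma)$ on $\mathcal X$ by
$$Q_\lambda(\mathcal Nh,k)=Q_\lambda(h,k)-\langle\mathcal M(\lambda)h,k\rangle.$$
Since $\mathcal M(\lambda)$ commutes with rotations, a fixed point of $\mathcal N$ solves \eqref{mode}. By \eqref{trace} and $\|h\|_{L^2}\leq\sqrt\eps\|h\|$, the matrix $\mathcal R$ and the lower order terms in \eqref{box} contribute $O(\sqrt\eps)\|h\|\|k\|$. Proposition \ref{response} and \eqref{QI} then give
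\begin{equation}\label{normconv}
\|\mathcal N-\mathcal IK\mathcal T\|=o(1).
\end{equation}
Since $\mathcal T\mathcal I=\mathrm{Id}$,
$$(\nu-\mathcal IK\mathcal T)^{-1}=\nu^{-1}\big(1+\mathcal IK(\nu-K)^{-1}\mathcal T\big).$$
This is uniformly bounded for $\nu\in\pa\Delta$, and the associated spectral projection has rank one. By \eqref{normconv}, for small $\eps$ the operator $\mathcal N$ has exactly one eigenvalue $\mu_\eps$ in $\Delta$. It is simple, it depends continuously on $\sigma$, and $\mu_\eps=\mu+o(1)$. A normalized eigenvector has the form
\begin{equation}\label{eigvec}
h=\mathcal Ia+o(1),\qquad Ka=\mu a.
\end{equation}

The operator $\mathcal N$ commutes with the complex conjugation of tensor fields. Hence $\mu_\eps$ is real and $h$ can be taken real. By \eqref{sign}, there is $\sigma\in(\sigma_-,\sigma_+)$ such that $\mu_\eps=1$. We obtain a nonzero solution of \eqref{mode} satisfying \eqref{rate}. It is smooth by Lemma \ref{fredholm}.

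The linearization of $C$ along $e^{\lambda t}h$ solves \eqref{gaugeeq} with $g=g^0$. It vanishes by Lemma \ref{gauge}. Thus $e^{\lambda t}(h,\phi)$ solves the linearization of \eqref{vlasov}, \eqref{einstein}.

Let $\mathcal Z$ be the traceless tangential part of the linearization of $\Ric^\alpha{}_\beta$. By the linearized Einstein equations, it equals the same part of $8\pi S[\phi]$, up to a term $O(\eps^{-1}\mathbf 1_{\mathcal L}|h|)$. Suppose that $\mathcal Z=0$. Then \eqref{trace} gives
$$\int S[\phi]\cdot\bar k=O(\sqrt\eps)\|k\|$$
for all $k=\mathcal I\tilde a$ with $\tilde a\in L^2(I;\Sym_2)$. By Proposition \ref{response} and \eqref{eigvec}, the component of $\mu a$ in $\Sym_2$ is $o(1)$. But by Proposition \ref{limit} this component is bounded from below on our compact set of parameters. Hence $\mathcal Z\neq0$ for small $\eps$.

Finally, a change of coordinates does not alter the eigenvalues of $\Ric^\alpha{}_\beta$, so it does not split the double eigenvalue. The Lie derivative of the background tensor $\Ric^\alpha{}_\beta$ along any vector field thus has $\mathcal Z=0$, and our solution is not of this form.
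\end{proof}

\section{An approximate solution of high order}\label{sec:app}

From now on $\eps$ is fixed, small enough for Theorem \ref{linear} and Lemma \ref{gauge} to apply, and constants may depend on it. We fix one of the modes $e^{\lambda t}(h,\phi)$ of Theorem \ref{linear}.

\begin{prop}\label{approx}
For every $J\geq1$ there are real functions
$$(g^a,f^a)=(g^0,f^0)+e^{\lambda t}(h,\phi)+\sum_{j=2}^Je^{j\lambda t}\big(h_j(t),\phi_j(t)\big)$$
with the following properties. The $h_j$ and $\phi_j$ are polynomials in $t$ with coefficients in $H^\infty$, and $\phi_j$ is supported in $\supp f^0$. As $t\to-\infty$, the pair $(g^a,f^a)$ solves the reduced system \eqref{vlasov}, \eqref{reduced} up to an error which is $O(e^{(J+1/2)\lambda t})$ in every Sobolev space.
\end{prop}
\begin{proof}
Insert the expansion in the reduced system and use Taylor's formula. The coefficient of $e^{j\lambda t}$ vanishes if $e^{j\lambda t}(h_j,\phi_j)$ solves the linearized reduced system with a source
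$$e^{j\lambda t}\sum_mt^m(a_m,b_m),$$
which is a finite sum determined by the previous terms. Here $a_m\in H^\infty$ is the source in the wave equation. The source $b_m\in H^\infty$ in the Vlasov equation is a sum of Poisson brackets containing $f^0$ or some $\phi_i$, so it is supported in $\supp f^0$.

For $\re\nu>0$, consider a source $e^{\nu t}(a,b)$ of this kind. We eliminate the distribution function by means of $R_\nu$ and apply $\mathcal M(\nu)^{-1}$. By Lemmas \ref{flow} and \ref{fredholm}, this gives a solution $e^{\nu t}\mathcal G(\nu)(a,b)$, where $\mathcal G$ is meromorphic with values in every Sobolev space and preserves the support condition. Then
$$e^{j\lambda t}(h_j,\phi_j)=\operatorname*{Res}_{\nu=j\lambda}\ \sum_m\frac{m!\,e^{\nu t}}{(\nu-j\lambda)^{m+1}}\,\mathcal G(\nu)(a_m,b_m)$$
solves the required equation and has the required form, whether or not $j\lambda$ is a pole of $\mathcal G$. We take its real part. The error after $J$ steps is bounded by $e^{(J+1)\lambda t}$ times a polynomial in $|t|$.
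\end{proof}

\section{Proof of Theorem \ref{main} (nonlinear estimates)}\label{sec:nonlin}

\subsection{The energy estimate}
The equation \eqref{reduced} has the form
\begin{equation}\label{qlw}
g^{\mu\nu}\pa_\mu\pa_\nu g_{\alpha\beta}=\mathcal P_{\alpha\beta}(x,g,\pa g)+\int\mathcal Q_{\alpha\beta}(g,p)f\,dp,
\end{equation}
with smooth $\mathcal P$ and $\mathcal Q$, whose dependence on $x$ is bounded together with all derivatives. For a pair $V=(k,\varphi)$ we write
$$\|V\|_s=\|k\|_{H^{s+1}}+\|\pa_tk\|_{H^s}+\|\varphi\|_{H^s},\qquad s\geq6.$$
We use the classical local existence theorem for the reduced system \cite{CB,Ri}, in the following form. Data for which $\|(g-g^0,f-f^0)\|_s$ is small and $f$ is supported in the interior of $\mathcal O$ launch a unique solution, continuous for this norm. The solution can be continued as long as this norm stays small and the support stays in a compact subset of the interior of $\mathcal O$. Neither the constraints nor the sign of $f$ play a role in this statement.

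Let $(g,f)$ be the solution which has the same Cauchy data as $(g^a,f^a)$ at time $-T$. Set $V=(k,\varphi)=(g-g^a,f-f^a)$. Suppose that on some time interval
\begin{equation}\label{boot}
\|V\|_s\leq\delta_0,\qquad\|(g^a-g^0,f^a-f^0)\|_{s+2}\leq\delta_0,\qquad\supp f\subset\mathcal O,
\end{equation}
where $\delta_0$ is a small constant, and that $\|\pa_t^2g^a\|_{H^s}\leq\delta_0$. Let $\mathcal F$ denote the error terms of Proposition \ref{approx}. Subtracting the equations gives
\begin{align*}
g^{\mu\nu}\pa_\mu\pa_\nu k&=\big((g^a)^{\mu\nu}-g^{\mu\nu}\big)\pa_\mu\pa_\nu g^a+\mathcal P(x,g,\pa g)-\mathcal P(x,g^a,\pa g^a)\\
&\qquad+\int\big(\mathcal Q(g,p)f-\mathcal Q(g^a,p)f^a\big)dp-\mathcal F_1,\\
\pa_t\varphi+\{\varphi,H[g]\}&=-\{f^a,H[g]-H[g^a]\}-\mathcal F_2.
\end{align*}
By the Moser estimates, both right-hand sides are bounded in $H^s$ by $C\|V\|_s+\|\mathcal F\|_{H^s}$. No derivative is lost, because the terms with the largest number of derivatives fall on the smooth functions $g^a$ and $f^a$. The Hamiltonian vector field of $H[g]$ is divergence free and bounded in $H^s(\mathcal O)$. The usual energy estimates for wave and transport equations therefore give
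\begin{equation}\label{energy}
\|V(t)\|_s\leq C\int_{-T}^te^{C_0(t-t')}\|\mathcal F(t')\|_{H^s}\,dt'.
\end{equation}
The constant $C_0$ depends on $s$ and on the shell, but not on $J$ or $T$.

Choose $J\geq2$ such that $J\lambda\geq C_0$. Then \eqref{energy} gives
\begin{equation}\label{Vest}
\|V(t)\|_s\leq C_Je^{(J+1/2)\lambda t}.
\end{equation}
In particular $g-g^0=O(e^{\lambda t})$ in $C^1$. The first integrals $e_\eps$ and $L$ of the shell then vary by $O(e^{\lambda t})$ along the characteristics of $H[g]$ between times $-T$ and $t$. Since $f(-T)$ is supported in $\supp f^0$, the support of $f(t)$ stays in a fixed compact subset of the interior of $\mathcal O$ if $t$ is sufficiently negative.

Thus there is $t_0$, independent of $T$, such that the assumptions \eqref{boot} are strictly improved for $t\leq t_0$. By continuation, the solution exists on $[-T,t_0]$ and satisfies \eqref{Vest}. We let $T\to\infty$ and extract a subsequence which converges locally in $C^3$ for $g$ and in $C^1$ for $f$. The limit solves the reduced system on $(-\infty,t_0]\times\R^3$, and
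\begin{equation}\label{ancient}
\big\|(g,f)-(g^0,f^0)-e^{\lambda t}(h,\phi)\big\|_s\lesssim e^{3\lambda t/2}.
\end{equation}
By \eqref{qlw}, the corresponding bound also holds for the second time derivative of the metric in $H^{s-1}$.

\subsection{Conclusion}
The one-form $C$ associated with this solution satisfies \eqref{gaugeeq} and is $O(e^{\lambda t})$. By Lemma \ref{gauge} it vanishes. Hence $(g,f)$ solves \eqref{vlasov}, \eqref{einstein}, and in particular the constraints hold on each slice. The function $f$ is constant along the characteristics and converges uniformly to $f^0\geq0$ as $t\to-\infty$. Therefore $f\geq0$.

It remains to estimate $\mathcal D[g]$. The tensor $\mathcal Z$ of Section \ref{sec:mode} is continuous, nonzero, and supported in the closure of $\{\rho>0\}$. We can thus choose $x_*$ with $\mathcal Z(x_*)\neq0$ and $\rho(x_*)>0$. Up to a common shift, the eigenvalues of the Ricci tensor of $g^0$ at $x_*$ are
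$$-8\pi\rho,\qquad8\pi p_r,\qquad8\pi p_T,\qquad8\pi p_T.$$
Since $0\leq p_r\lesssim\eps\rho$ and $p_T\geq c\rho$, the first two are simple. By \eqref{ancient}, the double eigenvalue is perturbed by $e^{\lambda t}$ times the eigenvalues of the tangential block of the linearized Ricci tensor, up to $o(e^{\lambda t})$. This block is a real symmetric $2\times2$ matrix with nonzero traceless part, so its eigenvalues are distinct. Consequently
$$\mathcal D[g](t,x_*)=c'e^{2\lambda t}\big(1+o(1)\big)\quad\text{as }t\to-\infty,\qquad c'>0.$$

Fix $t_1\leq t_0$ such that $d:=\mathcal D[g](t_1,x_*)>0$. By \eqref{ancient}, $\|(g-g^0,f-f^0)(t)\|_s\leq C_2e^{\lambda t}$. For small $\delta$, let $t^\delta=\lambda^{-1}\log(\delta/C_2)$ and $T^\delta=t_1-t^\delta$. The solution $(g,f)(t^\delta+\cdot)$ has all the properties stated in Theorem \ref{main}. \qed

\end{document}
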